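\documentclass[a4paper]{amsart}
\usepackage{amssymb,hyperref,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\median}{median}
\DeclareMathOperator{\Csp}{CSP}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Oh}{\widehat O}
\newcommand{\ind}{\hspace*{.4cm}}

\title[Faster Algorithms for Median-Closed Constraints]{Faster strongly polynomial algorithms for\\ median-closed semilinear constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A semilinear relation over $\Q$ is preserved by the median operation exactly when it is a conjunction of \emph{bends}: two-variable linear inequalities, possibly in disjunction with bounds on the two variables. Bodirsky and Mamino showed that satisfiability of $m$ bends on $n$ variables is in P, with a stated running time of $O(mn^4\log m)$. We lower this to $mn^3$ deterministically, and to $(k+1)mn$ in expectation, where $k$ counts the bends that are proper disjunctions. For a fixed median-closed constraint language the expected time is $mn^2$. Our bounds omit factors $n^{o(1)}(\log m)^{O(1)}$.

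The results are new even for $k=0$, that is, for linear systems with two variables per inequality. For these we obtain deterministic time $mn+m^{3/4}n^{3/2}$, which improves the bound $O(mn^2\log m)$ of Hochbaum and Naor from 1994, and expected time $mn$, which removes the term $m^{3/4}n^{3/2}$ from the randomised bound of Karczmarz. All our algorithms are strongly polynomial and always answer correctly.
\end{abstract}

\maketitle

\section{Introduction}
Linear systems with two variables per inequality (\emph{TVPI systems}) were among the first for which feasibility could be decided in strongly polynomial time~\cite{Megiddo}. Their solution sets are convex, and they are also closed under the componentwise median. Bodirsky and Mamino~\cite{BM} found that the second property alone is enough for tractability. They proved that the median-closed semilinear relations are the conjunctions of certain disjunctive constraints, called bends, and that such conjunctions can be solved in strongly polynomial time. Besides TVPI systems, this class contains 2-SAT and all constraints $x\in S$ with $S$ finite. They also proved that adding any other semilinear relation leads to NP-hardness. So their theorem cannot be extended to more semilinear relations unless P${}={}$NP, and the remaining question is how fast the problem can be solved. For $n$ variables and $m$ bends, the running time stated in~\cite{BM} is $O(mn^4\log m)$.

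For TVPI systems this question has a long history. After the work of Shostak~\cite{Shostak}, Aspvall and Shiloach~\cite{AS}, and Megiddo~\cite{Megiddo}, deterministic algorithms with about $mn^2$ operations were given by Cohen and Megiddo~\cite{CM} and by Hochbaum and Naor~\cite{HN}. The bound $O(mn^2\log m)$ of the latter is, to our knowledge, still the best deterministic strongly polynomial one; the more recent label-correcting algorithm of~\cite{DKNV} takes $O(m^2n^2)$ time. With randomisation, Cohen and Megiddo reached $\Ot(mn+n^3)$, and Karczmarz~\cite{Karczmarz} improved this to $\Ot(mn+m^{3/4}n^{3/2})$.

In this paper we improve the bound for bends and both bounds for TVPI systems (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}). In the table, $k\le m$ is the number of bends with more than one disjunct. The notation $\Ot$ hides factors $(\log m)^{O(1)}$, and $\Oh$ hides in addition a factor $2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$.

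\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
 & earlier bound & this paper\\ \hline
bends, deterministic & $O(mn^4\log m)$ \cite{BM} & $\Oh(mn^3)$\\
bends, randomised & $O(mn^4\log m)$ \cite{BM} & $\Oh((k+1)mn)$\\
fixed language, randomised & $O(mn^4\log m)$ \cite{BM} & $\Oh(mn^2)$\\
TVPI, deterministic & $O(mn^2\log m)$ \cite{HN} & $\Oh(mn+m^{3/4}n^{3/2})$\\
TVPI, randomised & $\Ot(mn+m^{3/4}n^{3/2})$ \cite{Karczmarz} & $\Oh(mn)$
\end{tabular}
\end{center}

For example, if $m=O(n)$ then the exponent of $n$ for bends drops from $5$ to $3$ with randomisation, and to $3.25$ without. For TVPI systems with $m=O(n)$ it drops from $2.25$ to $2$ with randomisation, and from $3$ to $2.25$ without. For TVPI systems with $m\ge n^2$ we do not improve the randomised bound, but we match it deterministically up to the hidden factors.

Like~\cite{CM,HN,Karczmarz}, we use parametric search~\cite{MegiddoParam} to enclose each coordinate of the greatest solution of a monotone system in an interval. We also use small vertex sets that meet long paths, as has been done for minimum ratio cycles~\cite{BHK,KS} and for TVPI systems~\cite{Karczmarz}; the term $m^{3/4}n^{3/2}$ comes from the same trade-off as in those papers. There are three new ingredients.

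First, we compare $n$ given values with the coordinates of the greatest solution in deterministic time $\Oh(mn)$. One comparison takes $O(mn)$ time by a procedure that goes back to~\cite{AS}, and the method of~\cite{CM} for doing all of them at once is randomised. Second, we avoid the cubic cost of working with a dense contracted graph. We evaluate that graph through the sparse graph it came from, use two evaluations to detect which of its optimal walks still depend on the parameter, and compute breakpoints only for a random sample of these. Third, we show that an infeasible linearisation of a system of bends reveals a variable that must cross a breakpoint. Combined with the parallel branching that Even, Itai, and Shamir~\cite{EIS} used for 2-SAT, this reduces bends to $\Ot(k+1)$ linear systems, without variable elimination.

\medskip
{\bf Outline.}
Section~\ref{sect:syntax} recalls bends and removes strict inequalities. Section~\ref{sect:monotone} collects known facts about monotone linear systems, and Section~\ref{sect:linear} gives our algorithms for such systems. Section~\ref{sect:bends} treats bends and ends with the main theorem. Open problems are listed in Section~\ref{sect:open}.

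\section{Semilinear Relations and Bends}\label{sect:syntax}
A relation over $\Q$ is \emph{semilinear} if it is defined by a Boolean combination of linear inequalities with rational coefficients. It is \emph{median-closed} if it contains the componentwise median of any three of its tuples. The problem $\Csp(\Q;R_1,\dots,R_\ell)$ asks whether a given conjunction of constraints $R_i(x_1,\dots,x_r)$ has a rational solution.

Running times count arithmetic operations, comparisons, and ordinary RAM steps; rational numbers are given as pairs of integers. An algorithm is \emph{strongly polynomial} if this count is polynomial in the number of input numbers and all numbers it computes have size polynomial in the input size. By padding, we assume that $m\ge n$ and that $n$ exceeds a suitable absolute constant.

\subsection{Bends}
A \emph{signed variable} is an expression $x$ or $-x$, where $x$ is a variable. We write $L$ for the set of signed variables and $u(s)$ for the value of $u\in L$ under an assignment $s$. A \emph{bound} is a formula $u\le d$ or $u<d$ with $u\in L$ and $d\in\Q$.

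\begin{definition}
A \emph{bend} is the disjunction of one, two, or three of the formulas
\[ u\circ_1 d_1,\qquad \alpha u+\beta v\circ_0 d_0,\qquad v\circ_2 d_2, \]
where $u,v\in L$, $\circ_i\in\{\le,<\}$, $d_i\in\Q$, and $\alpha,\beta\in\Q_{>0}$. It is \emph{proper} if it has at least two disjuncts. A conjunction of bends is called \emph{bijunctive}.
\end{definition}

This is Definition~3.1 of~\cite{BM}, with the signs moved into the variables and with omitted disjuncts in place of infinite constants. We allow $v=u$ and $v=-u$. The bijunctive formulas without proper bends are the TVPI systems, with strict inequalities permitted.

\begin{theorem}[{\cite[Theorem 3.2]{BM}}]\label{thm:syntax}
A semilinear relation is median-closed if and only if it has a bijunctive definition.
\end{theorem}

We use this theorem only for Corollary~\ref{cor:main}.

\subsection{Closing a formula}
Let $\Phi$ be bijunctive. Scale each disjunct so that its coefficients and its constant are integers. Let $M\ge1$ bound the sum of their absolute values in every disjunct, and put $D:=((n+1)M)^{n+1}$. For a weak inequality $\psi$ let $\psi^\circ:=\psi$. For a strict inequality $\psi$ of the form $t<d$, let $\psi^\circ$ be $t\le d-1/D$. The bijunctive formula $\Phi^\circ$ consists of
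\begin{itemize}
\item the bends of $\Phi$, with each disjunct $\psi$ replaced by $\psi^\circ$;
\item the \emph{gap} $\psi^\circ\vee(\neg\psi)^\circ$ for each bound $\psi$ that is a disjunct of a proper bend of $\Phi$;
\item the bounds $u\le D$ for all $u\in L$.
\end{itemize}
Repeated gaps are removed. Note that the two disjuncts of a gap exclude each other, and that every bound in a proper bend of $\Phi^\circ$ is a disjunct of a gap.

\begin{lemma}\label{lem:close}
Every solution of $\Phi^\circ$ solves $\Phi$. If $\Phi$ is satisfiable, then so is $\Phi^\circ$.
\end{lemma}
\begin{proof}
The first claim holds because $\psi^\circ$ implies $\psi$. For the second, fix a solution of $\Phi$ and collect the disjuncts and negated disjuncts that it satisfies. Replace each strict one, $t<d$, by $t+\delta\le d$, add $\delta\le1$, and maximise $\delta$. The optimum is positive. By Cramer's rule, it is attained at a point whose nonzero coordinates are quotients of integer determinants of order at most $n+1$ with entries in $[-M,M]$. These determinants lie in $[-D,D]$. Hence all coordinates lie in $[-D,D]$ and $\delta\ge1/D$, which gives a solution of $\Phi^\circ$.
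\end{proof}

\section{Monotone Systems}\label{sect:monotone}
A \emph{monotone system} $\Sigma$ consists of a directed multigraph $(V,E)$, with loops allowed, a strictly increasing affine map $g_e\colon\Q\to\Q$ for each $e\in E$, and vectors $l\le c$ in $\Q^V$. A \emph{solution} is a vector $z$ with $l\le z\le c$ and
\[ g_e(z_u)\le z_w\qquad\text{for every edge $e$ from $u$ to $w$.} \]
The solutions form a polytope that is closed under componentwise maximum and minimum. So if $\Sigma$ is satisfiable, it has a greatest solution, always denoted by $z^*$, and a least solution. Substituting $-z$ for $z$ gives the \emph{mirror image} of $\Sigma$. This is a monotone system in which the edges are reversed, their slopes are inverted, and the greatest and the least solution change roles. In this section and the next, $|V|=n$ and $|E|\le m$.

\subsection{Walks and tightness}
For a walk $P$ from $u$ to $w$, let $g_P$ be the composition of the maps along $P$, and let $\gamma(P)$ be its slope. The empty walk has the identity map. A \emph{path} is a walk without repeated vertices. Every solution satisfies $g_P(z_u)\le z_w$.

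Suppose that $\Sigma$ is satisfiable. We call $P$ \emph{tight} if $g_P(z^*_u)=z^*_w$; this holds if and only if all edges of $P$ are tight. A tight closed walk of slope greater than $1$ is called \emph{critical}. If $C$ is any closed walk at $v$ with $\gamma(C)>1$, then $z^*_v$ is at most the fixed point of $g_C$, with equality if $C$ is critical. We need the following form of a theorem of Shostak; a short proof is in Appendix~\ref{sect:appendix}.

\begin{proposition}[cf.~\cite{Shostak}]\label{prop:shostak}
In a satisfiable monotone system, every vertex has a tight path to a vertex $w$ such that $z^*_w=c_w$ or $w$ lies on a critical closed walk.
\end{proposition}

\subsection{Hitting sets}
Repeatedly choosing a vertex that lies on the largest number of remaining paths gives the following standard bound.

\begin{lemma}[see~\cite{Lovasz}]\label{lem:hit}
Given at most $n^2$ paths, each with exactly $h\ge1$ edges, in a graph with $N\le n$ vertices, one can find a set of at most $1+(2N\ln n)/h$ vertices that meets all of them. The time is linear in the input size up to logarithmic factors, and the set is empty if no path is given.
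\end{lemma}

\section{Algorithms for Monotone Systems}\label{sect:linear}
We fix a monotone system $\Sigma$ and put $b:=2^{\lceil\sqrt{\log n\log\log n}\,\rceil}$. Then $b\ge(3\ln n)^2$, and both $b$ and $(\log n)^{O(\log_b n)}$ are $\Oh(1)$. Statements about $z^*$ assume that $\Sigma$ is satisfiable. All running time bounds hold whether or not it is.

\subsection{Locating many values}
A \emph{query} is a pair $(s,t)\in V\times\Q$. The query, or the value $t$ at $s$, is \emph{high} if $t>z^*_s$.

\emph{Propagation} from $(s,t)$ starts with the labels $y^0_s=t$ and $y^0_w=-\infty$ for $w\ne s$. Round $j$ computes
\[ y^j_w:=\max\bigl(\{y^{j-1}_w\}\cup\{g_e(y^{j-1}_u)\mid e\text{ is an edge from some $u$ to }w\}\bigr). \]
We say that $w$ is \emph{raised} in round $j$ if $y^j_w>y^{j-1}_w$, and that $s$ is raised in round $0$. If $w$ is raised in round $j\ge1$ through an edge from $u$, then $u$ was raised in round $j-1$, since otherwise $w$ would have received that label earlier. Following these edges backwards gives a walk $s=v_0,\dots,v_j=w$ that carries the labels $y^i_{v_i}$. We call it the \emph{trace} of $w$.

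\begin{lemma}\label{lem:trace}
Consider $h\ge1$ rounds of propagation from $(s,t)$.
\begin{enumerate}
\item If the last label of a trace is high, then all its labels are high. In particular, if any label is high then $(s,t)$ is high.
\item A nonempty closed subwalk $C$ of a trace has $\gamma(C)>1$ if and only if its first label is high.
\item If $(s,t)$ is high, then $y^h_w>c_w$ for some $w$, or some vertex is raised to a high label in round $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $e$ goes from $u$ to $w$ and $y\le z^*_u$, then $g_e(y)\le z^*_w$.

(2) Let $C$ start at $v$ with label $y$. Since $v$ is raised again at the end of $C$, we have $g_C(y)>y$. Subtracting $g_C(z^*_v)\le z^*_v$ gives $(\gamma(C)-1)(y-z^*_v)>0$.

(3) Suppose not, and put $z:=\max(z^*,y^{h-1})$. Then $l\le z\le c$. Moreover $y^h\le z$, because every label that changes in round $h$ is not high. So for an edge $e$ from $u$ to $w$ we have $g_e(z_u)\le\max(z^*_w,y^h_w)\le z_w$. Thus $z$ is a solution with $z_s\ge t>z^*_s$, a contradiction.
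\end{proof}

The procedure LOCATE in Figure~\ref{fig:locate} uses this lemma to replace a set of queries by logarithmically many sets that are $b$ times smaller. With fewer queries, it can afford to propagate further.

\begin{figure}[ht]
\fbox{\begin{tabular}{l}
// Input: a set $Q$ of at most $n$ queries.\\
// Task: if $\Sigma$ is satisfiable, mark exactly the high queries.\\[3pt]
01: If $Q=\emptyset$, return. Let $h:=\min(n,\lceil 4bn\ln n/|Q|\rceil)$ and $\mathcal P:=\emptyset$.\\
02: For each $q\in Q$ do\\
03: \ind Propagate from $q$ for $h$ rounds; call the final labels $y(q,w)$.\\
04: \ind If $y(q,w)>c_w$ for some $w$, mark $q$.\\
05: \ind For each vertex raised in round $h$ do\\
06: \ind\ind If its trace is a path, add the trace to $\mathcal P$.\\
07: \ind\ind Otherwise pick a nonempty closed subwalk $C$, and mark $q$ if $\gamma(C)>1$.\\
08: Let $H$ be a hitting set for $\mathcal P$ (Lemma~\ref{lem:hit}).\\
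09: For each $x\in H$, sort the finite values $y(q,x)$ and find the high ones by binary search.\\
\ind\ind The $|H|$ searches run in parallel, with one recursive call for each step.\\
10: Mark each $q$ for which some $y(q,x)$ with $x\in H$ was found to be high.
\end{tabular}}
\caption{The procedure LOCATE.}\label{fig:locate}
\end{figure}

\medskip
{\bf Running time.}
We have $|Q|h=\Ot(bn)$. Each query costs $O(mh)$ for propagation and $O(nh)$ for its traces. So one call takes $\Ot(bmn)$ time apart from its $O(\log n)$ recursive calls. If $h=n$, then no trace is a path and $H=\emptyset$. Otherwise $|Q|>4b\ln n$, and Lemma~\ref{lem:hit} gives $|H|\le1+|Q|/(2b)\le|Q|/b$. The recursion therefore has depth $O(\log_b n)$, and the total time is
\[ \tau:=\Ot(bmn)\cdot(\log n)^{O(\log_b n)}=\Oh(mn). \]

{\bf Correctness of LOCATE.}
By induction on $|Q|$, the recursive calls are correct. A query is marked only if one of its labels is high; for line 07 this is Lemma~\ref{lem:trace}(2). So marked queries are high by Lemma~\ref{lem:trace}(1). Conversely, let $q$ be high and not marked in line 04. By parts (3) and (1) of the lemma, some vertex raised in round $h$ has a trace whose labels are all high. If this trace is not a path, then $q$ is marked in line 07. If it is a path, it contains some $x\in H$. Labels never decrease, so $y(q,x)$ is high and $q$ is marked in line 10. \qed

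\medskip
From now on, an \emph{interval} has the form $[p,q)$ with $p<q$. Suppose that some vertices $s$ each have an interval $I_s\ni z^*_s$ and a finite list of points, with $N=m^{O(1)}$ points in total. The points split $I_s$ into smaller intervals. To \emph{cut} $I_s$ at these points means to replace it by the piece that contains $z^*_s$. By parallel binary search with LOCATE, all the intervals can be cut in total time $\Ot(N+\tau)$. If $\Sigma$ is unsatisfiable, the search still returns one of the pieces.

\subsection{Contracting the graph}
\begin{definition}
A \emph{level} consists of a set $W\subseteq V$, a set $F$ of at most $m^2$ edges on $W$, and an interval $J_x$ for each $x\in W$. An edge $e\in F$ stands for a walk of $\Sigma$ with the same endpoints, and is stored as the map $g_e$ of that walk. At most $m$ edges enter each vertex. If $\Sigma$ is satisfiable, we require $z^*_x\in J_x$.
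\end{definition}

The \emph{first level} has $W=V$, $F=E$, and $J_x=[l_x,c_x+1)$. The procedure CONTRACT in Figure~\ref{fig:contract} turns a level into the next one. It also updates a vector $\hat c$ of upper bounds for $z^*$, which initially equals $c$.

The procedure propagates a symbolic label $t\in I_s$ from every $s\in W$. After round $j$, the label at $w$ is either undefined or an affine map $A^j_{s,w}$ with
\begin{equation}\label{eq:inside}
A^j_{s,w}(I_s)\subseteq J_w .
\end{equation}
In round $j$, the \emph{row} $\rho_{s,w}$ is the pointwise maximum of the following maps, which we call its \emph{members}:
\[ A^{j-1}_{s,w}\qquad\text{and}\qquad g_e\circ A^{j-1}_{s,x}\quad\text{for the edges $e\in F$ from some $x$ to $w$.} \]
Undefined maps are left out, and if a row has no members then $A^j_{s,w}$ is undefined. By remembering which member is chosen, we associate with $A^j_{s,w}$ a walk in $F$ from $s$ to $w$ that has at most $j$ edges and has this map. We call it the \emph{recorded walk}. The implementation of line 03 is deferred to Section~\ref{sect:straighten}.

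\begin{figure}[ht]
\fbox{\begin{tabular}{l}
// Input: a level $(W,F,J)$ and an integer $r\ge1$.\\[3pt]
01: For $s\in W$ let $I_s:=J_s$ and $A^0_{s,s}:=\mathrm{id}$; for $w\neq s$ leave $A^0_{s,w}$ undefined.\\
02: For $j=1,\dots,3r$ do\\
03: \ind Cut the intervals until each row $\rho_{s,w}$ agrees on $I_s$ with a member; call it $A^j_{s,w}$.\\
04: \ind Cut each $I_s$ at the preimages under $A^j_{s,w}$ of the endpoints of $J_w$, for all $w$.\\
\ind\ind\ind // Now $A^j_{s,w}(I_s)$ lies inside, entirely below, or entirely above $J_w$.\\
05: \ind If some $A^j_{s,w}(I_s)$ lies above $J_w$, stop and report that $\Sigma$ is unsatisfiable.\\
06: \ind Make $A^j_{s,w}$ undefined whenever $A^j_{s,w}(I_s)$ lies below $J_w$.\\
07: For each $s$ where $A^r_{s,s}$ has slope $>1$, let $\hat c_s$ be the minimum of $\hat c_s$ and its fixed point.\\
08: Let $\mathcal P$ contain the recorded walks of the maps $A^r_{s,w}$ that are paths with exactly $r$ edges.\\
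09: Let $W'\subseteq W$ be a hitting set for $\mathcal P$ (Lemma~\ref{lem:hit}).\\
10: Let $F'$ have an edge from $s$ to $w$ with map $A^{3r}_{s,w}$, for all $s,w\in W'$ where this is defined.\\
11: Return the level $(W',F',(I_s)_{s\in W'})$.
\end{tabular}}
\caption{The procedure CONTRACT.}\label{fig:contract}
\end{figure}

If $r\ge|W|$ then $\mathcal P$ and $W'$ are empty. So Lemma~\ref{lem:hit} gives, in all cases,
\begin{equation}\label{eq:shrink}
|W'|\le(3|W|\ln n)/r .
\end{equation}

\begin{lemma}\label{lem:dominate}
If $\Sigma$ is satisfiable, CONTRACT does not stop in line 05. Moreover, let $P$ be a tight walk in $F$ from $s$ to $w$ with at most $j\le3r$ edges. Then $A^j_{s,w}$ is defined, and its recorded walk is tight and has slope at least $\gamma(P)$.
\end{lemma}
\begin{proof}
Each $A^j_{s,w}$ is the map of a walk, so $A^j_{s,w}(z^*_s)\le z^*_w\in J_w$. Since $z^*_s\in I_s$, line 05 never applies.

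We show by induction on $j$ that $A^j_{s,w}$ is defined and at least $g_P$ on $I_s$. This is clear for $j=0$. For $j\ge1$, apply the induction hypothesis to $P$ if it has fewer than $j$ edges, and to $P$ without its last edge otherwise. In both cases $\rho_{s,w}$ has a member that is at least $g_P$ on $I_s$, so the same holds for the member chosen in line 03. Its value at $z^*_s$ is then $z^*_w$, so it survives line 06 and its walk is tight. The claim about slopes follows because $I_s$ contains points to the right of $z^*_s$.
\end{proof}

The proof of the next lemma adapts the way in which hitting sets are used to find negative cycles in~\cite{BHK,KS}.

\begin{lemma}\label{lem:survive}
Let $K$ be a strongly connected component of the graph of tight edges of $\Sigma$. Suppose that $F$ has a critical closed walk with vertices in $K$. Then after CONTRACT we have $\hat c_s=z^*_s$ for some $s\in K$, or $F'$ has a critical closed walk with vertices in $K$.
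\end{lemma}
\begin{proof}
Note that a tight walk with both ends in $K$ stays in $K$, and that line 07 preserves $\hat c\ge z^*$. Among the critical closed walks of $F$ in $K$, choose $C$ with the fewest edges. If $C$ has at most $r$ edges and starts at $s$, then the recorded walk of $A^r_{s,s}$ is critical by Lemma~\ref{lem:dominate}, and line 07 sets $\hat c_s=z^*_s$.

Otherwise, split $C$ into blocks of exactly $r$ edges and a remainder of fewer than $r$ edges. Replace each block, say from $s$ to $w$, by the recorded walk of $A^r_{s,w}$. By Lemma~\ref{lem:dominate}, the result $C'$ is again critical. By the choice of $C$, each new block has exactly $r$ edges. Each new block is also a path. Indeed, a nonempty closed subwalk of it with slope greater than $1$ would be a shorter critical closed walk, and one with slope at most $1$ could be removed from $C'$ to leave a shorter critical closed walk.

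Hence every new block belongs to $\mathcal P$, and we can choose a position on it whose vertex lies in $W'$. These positions divide $C'$ into tight walks between vertices of $W'$, each with at most $3r$ edges. By Lemma~\ref{lem:dominate}, each of them can be replaced by a tight edge of $F'$ with at least the same slope. This gives a critical closed walk in $F'$.
\end{proof}

\subsection{Straightening the rows}\label{sect:straighten}
The graph $F'$ may be dense even if $\Sigma$ is sparse. However, all its edges can be applied at once without looking at them individually.

\begin{definition}
An \emph{evaluator} for a level $(W,F,J)$ is a procedure with the following behaviour. Its input is a set $X\subseteq W$ and a label $y_x\in J_x$ for each $x\in X$. For each $w\in W$ that is entered by an edge from $X$, it returns the maximum of $g_e(y_x)$ over the edges $e\in F$ from some $x\in X$ to $w$, and an edge that attains it. It handles labels only by applying affine maps and making comparisons.
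\end{definition}

The first level has an evaluator with running time $O(m)$.

\begin{lemma}\label{lem:evaluate}
If a level has an evaluator with running time at most $\mu$, where $\mu\ge m$, then the level returned by CONTRACT has an evaluator with running time $O(r\mu)$.
\end{lemma}
\begin{proof}
Let labels $y_s\in I_s$ be given for $s\in X\subseteq W'$. Starting from these labels, repeat the following step $3r$ times. Call the old evaluator, give each $w\in W$ the larger of its present label and the returned value (where these exist), and discard the result if it lies below $J_w$.

We claim that after $j$ steps the label at $w$ is the maximum of $A^j_{s,w}(y_s)$ over those $s\in X$ for which the map is defined, and that $w$ has no label if there is no such $s$. This holds for $j=0$. If it holds for $j-1$, then by~\eqref{eq:inside} the labels are a valid input for the old evaluator. Increasing maps commute with maxima, so the result at $w$ before discarding is $\max_{s\in X}\rho_{s,w}(y_s)$. By lines 03--06, each term of this maximum either equals $A^j_{s,w}(y_s)\in J_w$, or lies below $J_w$ while $A^j_{s,w}$ is undefined. This proves the claim.

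Along with each label we carry the vertex $s\in X$ from which it descends. By the same induction, the label equals $A^j_{s,w}(y_s)$ for this $s$. For $j=3r$ and $w\in W'$ this identifies an edge of $F'$ that attains the maximum.
\end{proof}

A row is a convex piecewise affine function, and we call a point where its slope changes a \emph{kink}. The kinks of a row with $N$ members can be computed in $O(N\log N)$ time, and there are fewer than $N$ of them. The sampling argument in the next proof is of the kind familiar from computational geometry~\cite{Clarkson,Chan}.

\begin{lemma}\label{lem:straighten}
Line 03 of CONTRACT can be carried out
\begin{enumerate}
\item deterministically in time $\Ot(|W|(|F|+|W|)+\tau)$;
\item in expected time $\Ot(|W|\mu+\tau)$, given an evaluator with running time at most $\mu$, where $\mu\ge m$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), compute all kinks of all rows and cut at them.

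For (2), call $\rho_{s,w}$ \emph{bad} if it has a kink in the interior of $I_s=[p,q)$. For a fixed $s$, all bad rows can be found in time $O(\mu)$, as follows. For $t\in I_s$, the labels $A^{j-1}_{s,x}(t)$ are a valid input for the evaluator by~\eqref{eq:inside}. So one call yields, for all $w$, the value $\rho_{s,w}(t)$ and a member that attains it. We make this call for $t=p$ and for $t=q-\eta$, where $\eta$ is a formal positive infinitesimal. In the second call, labels have the form $a-a'\eta$ and are compared lexicographically; the run is then the actual run for every sufficiently small rational $\eta>0$.

Let $A$ be the member returned for $w$ at $q-\eta$. If $A(p)=\rho_{s,w}(p)$, then convexity gives $\rho_{s,w}=A$ on $I_s$. Conversely, if the row is affine on $I_s$ then it equals $A$ there, because $A$ lies below it and touches it at an interior point. So the row is bad if and only if $A(p)\ne\rho_{s,w}(p)$, and if it is not bad we have found the required member.

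Now repeat the following step while there are bad rows. For each $s$ that has bad rows, draw $\lceil8\log_2m\rceil$ of them uniformly and independently, and compute their kinks. Then cut all intervals $I_s$ at their respective kinks. A row has at most $m+1$ members, so one step takes $\Ot(|W|\mu+\tau)$ time.

Consider one step and one $s$. The rows of $s$ have at most $|F|\le m^2$ kinks in total. So there are at most $4m^4$ subintervals of $I_s$ whose ends are kinks or ends of $I_s$. Call such a subinterval \emph{heavy} if more than half of the bad rows have a kink in its interior. The probability that no drawn row has a kink in the interior of a given heavy subinterval is at most $m^{-8}$. Hence, with probability at least $1-4nm^{-4}\ge1/2$, every heavy subinterval for every $s$ has a kink of a drawn row in its interior. In that event no new interval is heavy, whatever LOCATE answers, so the number of bad rows is at least halved for every $s$. The expected number of steps is therefore $O(\log n)$.
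\end{proof}

\subsection{Computing the greatest solution}
Our algorithm for monotone systems is shown in Figure~\ref{fig:solve}. Its randomised version uses Lemma~\ref{lem:straighten}(2) and $r=b$ in every contraction. Its deterministic version uses Lemma~\ref{lem:straighten}(1), with $r=r_0:=\lceil(n^2/m)^{1/4}\rceil$ in the first contraction and $r=b$ in all later ones.

\begin{figure}[ht]
\fbox{\begin{tabular}{l}
// Input: a monotone system $\Sigma$.\\
// Task: return its greatest solution, or report that it is unsatisfiable.\\[3pt]
01: Let $\hat c:=c$, and let $(W,F,J)$ be the first level.\\
02: While $W\ne\emptyset$, replace the level by the result of CONTRACT.\\
03: Repeat $n$ times:\\
04: \ind For each edge $e\in E$, from $u$ to $w$ say, let $\hat c_u:=\min(\hat c_u,g_e^{-1}(\hat c_w))$.\\
05: If $\hat c$ solves $\Sigma$, return it. Otherwise report that $\Sigma$ is unsatisfiable.
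\end{tabular}}
\caption{The procedure SOLVE.}\label{fig:solve}
\end{figure}

\medskip
{\bf Correctness of SOLVE.}
Line 05 returns only solutions, so we may assume that $\Sigma$ is satisfiable. Then $\hat c\ge z^*$ at all times. The last level is empty. So by Lemma~\ref{lem:survive}, every strongly connected component of the tight graph that contains a critical closed walk has a vertex $s$ with $\hat c_s=z^*_s$ after line 02. By Proposition~\ref{prop:shostak}, every vertex then has a tight path to a vertex where $\hat c$ and $z^*$ agree. Each pass of line 04 extends the agreement backwards along this path by at least one edge. Hence $\hat c=z^*$ in line 05. \qed

\medskip
{\bf Running time.}
By~\eqref{eq:shrink}, a contraction with $r=b$ divides $|W|$ by at least $\sqrt b$. So there are $O(\log_b n)$ levels $W_0,W_1,\dots$. Apart from line 03, CONTRACT takes $\Ot(r(|W|^2+\tau))$ time. Lines 03--05 of SOLVE take $O(mn)$ time.

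In the randomised version, Lemma~\ref{lem:evaluate} gives level $i$ an evaluator with running time $\mu_i=(Cb)^i\,Cm$, for an absolute constant $C$. By~\eqref{eq:shrink},
\[ |W_i|\,\mu_i\le(3C\ln n)^i\,Cmn=\Oh(mn). \]
Each level needs $3b$ applications of Lemma~\ref{lem:straighten}(2), so the expected time is $\Oh(mn)$.

In the deterministic version, the first contraction takes $\Oh(r_0mn)=\Oh(mn+m^{3/4}n^{3/2})$ time. Every later level has $|F|\le|W|^2$, so each later contraction takes $\Oh(|W_1|^3+mn)$ time. By~\eqref{eq:shrink}, $|W_1|^3=\Ot(n^3/r_0^3)=\Ot(m^{3/4}n^{3/2})$.

It remains to bound the size of the numbers. Every affine map that we compute belongs to a walk of $\Sigma$ of length at most $3n(3b)^{O(\log_b n)}=n^{O(1)}$, so its coefficients have polynomial size. A new endpoint of an interval is the crossing point of two such maps, or the preimage under one of them of an endpoint of the previous level. A label is the image of an endpoint under such a map, and each of the $O(\log n)$ recursion layers of LOCATE applies at most $n$ further maps $g_e$. Finally, an entry of $\hat c$ arises from an entry of $c$, or from the fixed point of a computed map, by at most $mn$ maps $g_e^{-1}$. So all numbers have polynomial size. \qed

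\begin{theorem}\label{thm:linear}
There are strongly polynomial algorithms that compute the greatest solution of a monotone system with $n$ vertices and $m$ edges, or correctly report that there is none, in expected time $\Oh(mn)$ and in deterministic time $\Oh(mn+m^{3/4}n^{3/2})$.
\end{theorem}

\section{An Algorithm for Bends}\label{sect:bends}
We now reduce bijunctive formulas to monotone systems. In this section it is convenient to write the constraint of an edge from $u$ to $w$ as an upper bound on $z_u$ in terms of $z_w$.

\subsection{Using an infeasible linearisation}
Consider a system $\Lambda$ with the constraints $l\le z\le c$, where $l\le c$, and $z_u\le\lambda_e(z_w)$ for each edge $e$ from $u$ to $w$, where $\lambda_e$ is affine and nondecreasing. In our application, $\lambda_e$ describes a nonlinear constraint only for $z_w\ge l_w$. The solutions of the nonlinear system will merely be \emph{subordinate} to $\Lambda$. By this we mean vectors $Z\le c$ with
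\[ Z_u\le\lambda_e(\max(Z_w,l_w))\qquad\text{for every edge $e$ from $u$ to $w$.} \]
If $\Lambda$ is unsatisfiable, then clearly each subordinate vector has a coordinate below $l$. The point of the next lemma is that one coordinate works for all of them.

\begin{lemma}\label{lem:forced}
Let $\Lambda$ have $n$ vertices and at most $m$ edges. With $O(\log m)$ calls to SOLVE and $O(mn)$ further time, one can find either the greatest solution of $\Lambda$, or a vertex $v$ such that $Z_v<l_v$ for every subordinate vector $Z$.
\end{lemma}
\begin{proof}
Absorb the edges with constant $\lambda_e$ into $c$. If now $c_v<l_v$ for some $v$, return $v$. Otherwise $\Lambda$ is a monotone system with $g_e=\lambda_e^{-1}$, and we call SOLVE. Suppose that there is no solution. Let $\Lambda_j$ be the system with only the first $j$ edges. By binary search, find $j$ such that $\Lambda_{j-1}$ is satisfiable and $\Lambda_j$ is not. Let the $j$-th edge start at $u$. Compute the least solution $a$ of $\Lambda_{j-1}$ by applying SOLVE to the mirror image.

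Let $Z$ be subordinate to $\Lambda$, and put $\delta:=a-Z$ and $\sigma:=a-l\ge0$. We look for a vertex $v$, independent of $Z$, with $\delta_v>\sigma_v$.

{\bf Claim.} $\delta_u>0$. Put $Z':=\max(Z,a)$, so that $l\le Z'\le c$. Every edge $e$ of $\Lambda$, from $p$ to $q$ say, satisfies $Z_p\le\lambda_e(Z'_q)$. The edges of $\Lambda_{j-1}$ also satisfy $a_p\le\lambda_e(Z'_q)$, so $Z'$ solves $\Lambda_{j-1}$. If $Z_u\ge a_u$, then $Z'_u=Z_u$ and $Z'$ satisfies the $j$-th edge too. This is impossible, and the claim follows.

For each edge $e$ of $\Lambda_{j-1}$ from $p$ to $q$ with $a_p=\lambda_e(a_q)$, draw an \emph{arc} from $q$ to $p$ whose weight $\theta$ is the slope of $\lambda_e$. The arcs are the tight edges of the mirror image of $\Lambda_{j-1}$. For such an arc, subordination says that
\begin{equation}\label{eq:arc}
\delta_p\ge\theta\,\min(\delta_q,\sigma_q).
\end{equation}
Let $X$ be the set of vertices reachable from $u$ along arcs. Suppose first that $\sigma_v=0$ for some $v\in X$, and choose such a $v$ nearest to $u$. The claim and~\eqref{eq:arc}, applied along a shortest path, give $\delta_v>0=\sigma_v$. We return $v$.

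Otherwise $\sigma$ is positive on $X$, and by~\eqref{eq:arc} so is $\delta$. Proposition~\ref{prop:shostak}, applied to the mirror image, shows that $X$ contains a closed walk of arcs whose weights have product greater than $1$. So it contains a simple cycle $v_0,\dots,v_\ell=v_0$ with this property. The Bellman--Ford algorithm, with products in place of sums, finds one in $O(mn)$ time. Let $\Theta_i$ be the product of its first $i$ weights, and put $\delta'_i:=\delta_{v_i}/\Theta_i$ and $\sigma'_i:=\sigma_{v_i}/\Theta_i$. By~\eqref{eq:arc} we have $\delta'_{i+1}\ge\min(\delta'_i,\sigma'_i)$, and therefore
\begin{equation}\label{eq:cycle}
\delta'_i\ge\min(\delta'_0,\sigma'_0,\dots,\sigma'_{i-1})\qquad\text{for }0\le i\le\ell .
\end{equation}
Let $i<\ell$ be the first index at which $\min(\sigma'_0,\dots,\sigma'_{\ell-1})$ is attained. Since $\delta'_\ell=\delta'_0/\Theta_\ell<\delta'_0$, inequality~\eqref{eq:cycle} for $\ell$ gives $\delta'_0>\sigma'_i$. Now~\eqref{eq:cycle} for $i$ gives $\delta'_i>\sigma'_i$. We return $v_i$, whose choice did not depend on $Z$.
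\end{proof}

\subsection{Piecewise systems}
A \emph{piecewise system} $\Pi$ has the constraints $z_w\ge-D$ for each vertex $w$, and $z_u\le f_e(z_w)$ for each edge $e$ from $u$ to $w$, where $f_e\colon\Q\to\Q\cup\{+\infty\}$ is nondecreasing. Each vertex $w$ comes with a finite set $T_w$ of \emph{breakpoints} greater than $-D$. They split $[-D,\infty)$ into pieces that are closed on the left and open on the right. For every edge $e$ into $w$, we require that on each piece $f_e$ is affine or constantly $+\infty$. We put $\kappa:=\sum_w|T_w|$. Note that the solutions of $\Pi$ are closed under componentwise maximum.

\begin{figure}[ht]
\fbox{\begin{tabular}{l}
// Input: a piecewise system $\Pi$ and a vector $U$.\\
// Task: return the greatest solution $z\le U$ of $\Pi$, or `None' if there is none.\\[3pt]
01: If $U_w<-D$ for some $w$, answer `None'.\\
02: Let $c:=U$, and let $l_w$ be the largest element of $T_w\cup\{-D\}$ that is at most $U_w$.\\
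03: Repeat (each iteration is a \emph{phase}):\\
04: \ind For each edge $e$, into $w$ say, let $\lambda_e$ be the piece of $f_e$ that starts at $l_w$.\\
05: \ind Apply Lemma~\ref{lem:forced} to the system $\Lambda$ given by $l$, $c$, and the finite $\lambda_e$.\\
06: \ind If it yields a solution, return that solution. Otherwise it yields a vertex $v$.\\
07: \ind If $l_v=-D$, answer `None'.\\
08: \ind Let $c_v:=l_v$, and then replace $l_v$ by its predecessor in $T_v\cup\{-D\}$.
\end{tabular}}
\caption{The procedure DESCEND.}\label{fig:descend}
\end{figure}

\begin{lemma}\label{lem:descend}
The procedure DESCEND in Figure~\ref{fig:descend} is correct and has at most $\kappa+1$ phases. If it returns $z$, the number of phases is at most $1+|\{(w,t)\mid t\in T_w,\ z_w<t\le U_w\}|$.
\end{lemma}
\begin{proof}
Let $l^+_w$ be the successor of $l_w$ in $T_w$, or $+\infty$ if there is none. We always have $l_w\le c_w\le l^+_w$ and $c\le U$. The invariant is that every solution $Z\le U$ of $\Pi$ satisfies $Z\le c$ and $Z_w<l^+_w$ for all $w$. It holds after line 02. It implies that $Z$ is subordinate to $\Lambda$, because
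\[ Z_u\le f_e(Z_w)\le f_e(\max(Z_w,l_w))=\lambda_e(\max(Z_w,l_w)). \]
So if line 06 yields $v$, then $Z_v<l_v$. Hence line 07 is correct and line 08 preserves the invariant.

Suppose that $z$ is returned. As $f_e$ is nondecreasing, $\lambda_e\le f_e$ on $[l_w,c_w]$, even if $c_w=l^+_w$. So $z$ solves $\Pi$. If $Z\le U$ is any solution of $\Pi$, then so is $\max(Z,z)$. This vector is subordinate to $\Lambda$ and at least $l$, so it solves $\Lambda$. Thus $Z\le z$.

Every phase except the last passes a new pair $(v,t)$, where $t\in T_v$ is the value of $l_v$ before line 08. We have $t\le U_v$, and if $z$ is returned then $z_v<t$ by the above. This gives both bounds.
\end{proof}

\subsection{Stable boxes}
Let $\Phi$ be bijunctive. We translate $\Phi^\circ$ into a piecewise system $\Pi$ with vertex set $L$. For TVPI systems this is the usual doubling of the variables; see~\cite{HMNT}. A vector $U\in\Q^L$ describes the \emph{box}
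\[ B(U):=\{s\mid u(s)\le U_u\text{ for all }u\in L\}. \]
If the box is nonempty, then $u$ takes on it exactly the values from $-U_{-u}$ to $U_u$. Let $U^0$ describe the box given by those conjuncts of $\Phi^\circ$ that are single bounds, so that $U^0_u$ is the least constant in such a bound on $u$.

Every other bend of $\Phi^\circ$ has the form $R(u,v)$, where $R\subseteq\Q^2$ is closed downwards. The condition $R(a,-t)$ is equivalent to $a\le f(t)$, where
\[ f(t):=\begin{cases}+\infty&\text{if the bound on $v$ is present and }t\ge-d_2,\\ \max\bigl(d_1,(d_0+\beta t)/\alpha\bigr)&\text{otherwise.}\end{cases} \]
Terms that belong to absent disjuncts are left out of the maximum; at least one term remains. The function $f$ is nondecreasing and right-continuous. It has at most two breakpoints, and none if the bend is not proper. We give $\Pi$ an edge from $u$ to $-v$ with this function, and symmetrically an edge from $v$ to $-u$. A vector $U$ satisfies these two edges if and only if
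\begin{equation}\label{eq:corners}
R(U_u,-U_{-v})\qquad\text{and}\qquad R(-U_{-u},U_v).
\end{equation}
We call $U$ \emph{stable} if $U\le U^0$, $U$ solves $\Pi$, and $B(U)\ne\emptyset$. A run of DESCEND \emph{succeeds} if it returns a vector with a nonempty box.

\begin{lemma}\label{lem:stable}
Let $U\le U^0$.
\begin{enumerate}
\item If $B(U)$ contains a solution of $\Phi^\circ$, then DESCEND succeeds on $U$.
\item If $U$ is stable and $\Phi^\circ$ is satisfiable, then $B(U)$ contains a solution of $\Phi^\circ$.
\item If $U$ is stable and every gap has a disjunct that holds throughout $B(U)$, then the centre of $B(U)$ solves $\Phi^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $s\in B(U)$ is a solution, then the vector $(u(s))_{u\in L}$ is at most $U$ and solves $\Pi$. So DESCEND returns a vector whose box contains $s$.

For (2) and (3), note that all points of $B(U)$ satisfy the single bounds. Let $R(u,v)$ be any other bend of $\Phi^\circ$.

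(2) Let $s$ be a solution, and define $s'\in B(U)$ by $x(s'):=\median(-U_{-x},x(s),U_x)$. If $u(s')\le u(s)$ and $v(s')\le v(s)$, then $s'$ satisfies the bend because $R$ is closed downwards. If $u(s')>u(s)$, then $u(s')=-U_{-u}$. Since $v(s')\le U_v$, the bend then holds by~\eqref{eq:corners}. The case $v(s')>v(s)$ is symmetric.

(3) By assumption, each bound in $R(u,v)$ is true throughout $B(U)$ or false throughout $B(U)$. If one of them is true, we are done. Otherwise both pairs in~\eqref{eq:corners} satisfy the two-variable inequality of the bend. So does their average, which is the value of $(u,v)$ at the centre.
\end{proof}

The complete algorithm is given in Figure~\ref{fig:main}. As in~\cite{EIS}, two branches are run side by side, so that the work spent on the abandoned one can be charged to the other.

\begin{figure}[ht]
\fbox{\begin{tabular}{l}
// Input: a bijunctive formula $\Phi$.\\
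// Task: return a solution of $\Phi$, or `No' if there is none.\\[3pt]
01: Compute $\Phi^\circ$, $\Pi$, and $U^0$.\\
02: Run DESCEND on $U^0$. If it succeeds, let $U$ be its result; otherwise answer `No'.\\
03: For each gap $u\le p\,\vee\,-u\le q$ of $\Phi^\circ$ do\\
04: \ind Obtain $U'$ from $U$ by replacing $U_u$ with $\min(U_u,p)$.\\
05: \ind Obtain $U''$ from $U$ by replacing $U_{-u}$ with $\min(U_{-u},q)$.\\
06: \ind Run DESCEND on $U'$ and on $U''$, alternating phases while both runs are active.\\
07: \ind As soon as one run succeeds, let $U$ be its result and abandon the other.\\
08: \ind If neither succeeds, answer `No'.\\
09: Return the centre of $B(U)$.
\end{tabular}}
\caption{Solving a bijunctive formula.}\label{fig:main}
\end{figure}

\medskip
{\bf Correctness.}
The vector $U$ is always stable and never increases. Once a gap has been processed, one of its disjuncts holds throughout $B(U)$. So line 09 returns a solution of $\Phi$, by Lemma~\ref{lem:stable}(3) and Lemma~\ref{lem:close}. Now suppose that $\Phi$, and hence $\Phi^\circ$, is satisfiable. Then line 02 succeeds by Lemma~\ref{lem:stable}(1). In each iteration, $B(U)$ contains a solution of $\Phi^\circ$ by Lemma~\ref{lem:stable}(2). This solution satisfies the current gap, so it lies in $B(U')$ or in $B(U'')$, and one of the two runs succeeds. So the algorithm does not answer `No'. \qed

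\medskip
{\bf Running time.}
Let $\nu$ be the number of gaps. Since $U$ never increases, each pair $(w,t)$ is counted in Lemma~\ref{lem:descend} for at most one of the runs whose result is adopted. These runs therefore have at most $\kappa+\nu+1$ phases in total. A competing run has at most one phase more than the adopted one. Finally, the at most two runs that lead to the answer `No' have at most $\kappa+1$ phases each. So
\begin{equation}\label{eq:phases}
\text{the total number of phases is }O(\kappa+\nu+1).
\end{equation}
Up to logarithmic factors, a phase takes the time of one call to SOLVE on the graph of $\Pi$.

If $\Phi$ has $m$ bends, of which $k$ are proper, then $\Pi$ has $2n$ vertices and $O(m)$ edges, and $\kappa+\nu=O(k)$. The running time is then $\Ot(k+1)$ times that of Theorem~\ref{thm:linear}.

Alternatively, we can first replace each set of parallel edges of $\Pi$ by one edge that carries the pointwise minimum of their functions. This does not change the solutions, and the minimum is again nondecreasing and right-continuous. The lower envelope of $N$ segments or rays has $O(N\log N)$ pieces and can be computed in $O(N\log^2N)$ time~\cite{SA}. So the new system has at most $4n^2$ edges and $\kappa+\nu=\Ot(m)$. Each phase now takes deterministic time $\Oh(n^3)$, and the total is $\Oh(mn^3)$.

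The number $D$, the breakpoints, and the maps $\lambda_e$ have polynomial size. The only numbers passed from one call of SOLVE to a later one are entries of a greatest solution, which become entries of $c$. By the description of $\hat c$ before Theorem~\ref{thm:linear}, each call increases their size by at most an additive term that is polynomial in the size of $\Phi$. So all numbers have polynomial size. \qed

\begin{theorem}\label{thm:main}
Let $\Phi$ be a conjunction of $m\ge n$ bends on $n$ variables, of which $k$ are proper. There are strongly polynomial algorithms that compute a rational solution of $\Phi$, or correctly report that there is none,
\begin{enumerate}
\item in expected time $\Oh((k+1)\,mn)$;
\item in deterministic time $\Oh\bigl((k+1)(mn+m^{3/4}n^{3/2})\bigr)$;
\item in deterministic time $\Oh(mn^3)$.
\end{enumerate}
In particular, TVPI systems can be solved in expected time $\Oh(mn)$ and in deterministic time $\Oh(mn+m^{3/4}n^{3/2})$.
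\end{theorem}

For a fixed constraint language, the factor $k+1$ can be replaced by $n$.

\begin{corollary}\label{cor:main}
Fix median-closed semilinear relations $R_1,\dots,R_\ell$. Instances of $\Csp(\Q;R_1,\dots,R_\ell)$ with $n$ variables and $m\ge n$ constraints can be solved in expected time $\Oh(mn^2)$ and in deterministic time $\Oh(mn^2+m^{3/4}n^{5/2})$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:syntax}, we can fix a bijunctive definition of each $R_i$. Substituting these definitions gives a formula $\Phi$ with $O(m)$ bends, all obtained from a fixed finite list by substituting variables. The same number $D$ is used throughout $\Phi^\circ$. So each vertex of $\Pi$ has $O(1)$ distinct breakpoints, and each variable occurs in $O(1)$ distinct gaps. By~\eqref{eq:phases} there are $O(n)$ phases, and the claim follows from Theorem~\ref{thm:linear}.
\end{proof}

\section{Conclusion and Open Problems}\label{sect:open}
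Up to subpolynomial factors, a TVPI system can be solved in the expected time of one run of the Bellman--Ford algorithm, and each proper bend adds at most the same amount again. Three questions remain open.

Can the expected time $\Oh(mn)$ be achieved deterministically when $m<n^2$? Randomness enters only in Lemma~\ref{lem:straighten}(2).

Can the factor $2^{O(\sqrt{\log n\log\log n})}$ be made polylogarithmic? It comes from the binary searches in the recursion of LOCATE, and from the loss of a logarithmic factor in each hitting set.

Finally, our algorithm solves each linearisation from scratch, although two consecutive phases of DESCEND differ only at one vertex. Reusing work between phases might give time $\Oh(mn^2)$ for all bijunctive formulas, a bound that we have proved only for fixed languages and for $k=O(n)$.

\appendix
\section{Proof of Proposition~\ref{prop:shostak}}\label{sect:appendix}
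Let $X$ be the set of vertices that can be reached from a vertex $s$ along tight edges. Suppose that $z^*_w<c_w$ for all $w\in X$ and that no critical closed walk meets $X$. Then removing a closed subwalk from a tight walk that starts at $s$ does not decrease its slope. So for $w\in X$, the slopes of the tight walks from $s$ to $w$ have a maximum $d_w>0$. Put $d_w:=0$ for $w\notin X$.

Every tight edge $e$ from $u$ to $w$ satisfies $\gamma(e)d_u\le d_w$. Hence $z^*+\varepsilon d$ satisfies all tight edges for every $\varepsilon>0$. For small $\varepsilon$ it also satisfies the other edges and the bounds $l$ and $c$. Since $d_s>0$, this contradicts the maximality of $z^*$. \qed

\end{document}
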